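\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ow}{\overline{w}}
\newcommand{\Lout}{L^{\mathrm{out}}}
\newcommand{\mean}[1]{\langle #1\rangle}

\begin{document}

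\title[A prescribed number of periodic Reeb orbits]{Reeb flows with a
prescribed number of periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $n\geq 3$ and every $k\geq n+3$ we construct smooth, strictly convex
hypersurfaces in $\R^{2n+2}$ with exactly $k$ closed characteristics.
This disproves the conjecture that the number of closed characteristics
is either $n+1$ or infinite. For $n\geq 13$ we also realise $k=n+2$, so
in these dimensions the finite numbers that occur are precisely the
integers $k\geq n+1$. There are analogous results for Boothby--Wang
bundles, for Finsler metrics on spheres, and for Hamiltonian
diffeomorphisms. All of them come from a construction that adds critical
points to the Hamiltonian of a linear torus flow without creating any
other periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}
The Finsler metrics on $S^m$ discovered by Katok~\cite{kato73}, see
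also~\cite{zill83}, have only $2\lfloor(m+1)/2\rfloor$ closed geodesics,
and an irrational ellipsoid in $\R^{2n+2}$ has only $n+1$ closed
characteristics. Albers, Geiges and Zehmisch~\cite{agz18} obtained
further examples of this kind by lifting Hamiltonian circle actions to
Boothby--Wang bundles. Their closed, connected contact manifolds of
dimension $2n+1$ carry $n+1+a(n-1)$ periodic Reeb orbits, where $a$ is any
non-negative integer. For $n=2$ this gives all numbers $\geq 3$. For
larger $n$ it leaves infinitely many gaps, and in every dimension the
manifold has to change with the number of orbits.

On a fixed manifold, no such freedom has been expected. The Reeb
version of the Hofer--Zehnder conjecture, see
\cite{guer15,cgg24,cgg26}, says that a star-shaped hypersurface in
$\R^{2n+2}$ with finitely many closed characteristics has exactly $n+1$ of
them. For $n=1$ this is a theorem~\cite{hwz98,chhl23}. \c{C}ineli,
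Ginzburg and G\"urel have shown that a dynamically convex hypersurface
has at least $n+1$ closed characteristics~\cite{cgg24}. If in addition the
flow is non-degenerate, they prove the conjecture for centrally symmetric
hypersurfaces~\cite{cgg24} and for $n=2$, and for $n\geq 2$ they
bound any finite number of orbits by $2n-1$~\cite{cgg26}.
Abreu and Macarini~\cite{abma26} observe that all known contact forms with
finitely many periodic orbits are non-degenerate, and they conjecture
that this is always so. For Hamiltonian diffeomorphisms of $\CP^n$,
Shelukhin~\cite{shel22} proved that more than $n+1$ fixed points, counted
with the rank of their local Floer homology, force infinitely many
periodic points.

In this paper we show that the number of periodic orbits can be
prescribed almost at will, without changing the contact structure.
\emph{For $n\geq 3$, every $k\geq n+3$ is the number of closed
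characteristics on a smooth, strictly convex hypersurface
in~$\R^{2n+2}$. For $n\geq 13$ this holds for every $k\geq n+1$}, which by
\cite{cgg24} is the largest possible range. So the Hofer--Zehnder conjecture
for Reeb flows fails in every dimension $2n+1\geq 7$, and so does
the non-degeneracy conjecture. The precise statements,
which include Finsler metrics and Hamiltonian diffeomorphisms, are
Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Our method does not
decide the case of $S^5$, nor that of $n+2$ orbits on $S^{2n+1}$ for
$3\leq n\leq 12$.

In Section~\ref{section:reeb} the lifting construction of~\cite{agz18}
reduces these results to a local one, Theorem~\ref{thm:local}: the
Hamiltonian of a linear flow on the cotangent bundle of a torus can be
changed on a compact set so that it acquires finitely many critical
points, but no other periodic orbits.

Section~\ref{section:local} contains the proof of that theorem. Here is an
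outline. We write down Hamiltonians $A_\delta$ that do not depend on the
momenta $p$ transverse to the flow. They are conjugate to the linear one
for $\delta>0$, and $A_0$ has entire $p$-spaces of critical points. We pass
from $A_\delta$ to $A_{\delta/2}$, then to $A_{\delta/4}$, and so on, in ever
smaller invariant regions. In the limit, a single point of each critical
$p$-space remains. The cut-off in $p$ needed at each step may make the
frequencies of the invariant tori vary, which would create periodic orbits.
A counterterm prevents this, but it depends on the energy
on the scale~$\delta$, which is too fine for smooth convergence. We therefore
build a flat direction into the model, along which the energy is
$\pm\rme^{-1/|y|}$. As a function of~$y$, the fine part of the counterterm
has derivatives that grow only like powers of $|\log\delta|$, and it can be
traded for a perturbation that is small with many derivatives.

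Several ingredients are borrowed. Passing to a limit of conjugates of a
linear system is the method of Anosov and Katok~\cite{anka70}, although our
frequencies are fixed and Diophantine. The linearisation of $A_\delta$ is
essentially Kolmogorov's argument for time changes~\cite{kolm53}, and
counterterms in KAM theory go back to Moser~\cite{mose67}. The local
model was suggested by the trap for Reeb orbits of Geiges, R\"ottgen and
Zehmisch~\cite{grz14}.

\section{Prescribing the number of periodic orbits}
\label{section:reeb}
Smooth means $C^\infty$, and periodic orbits are counted geometrically,
that is, without their iterates.

\begin{thm}
\label{thm:main}
Let $(B,\omega)$ be a closed, connected symplectic manifold with an
effective Hamiltonian action of a torus of dimension at least~$3$ that has
a finite number $k_0$ of fixed points. Let $k\geq k_0$. If the torus has
dimension less than~$13$, assume that $k\neq k_0+1$.

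(a) There are Hamiltonian diffeomorphisms of $B$, arbitrarily
$C^\infty$-close to the identity, with exactly $k$ periodic points.

(b) If $(M,\alpha)$ is a Boothby--Wang bundle over $(B,\omega)$, there are
contact forms defining $\ker\alpha$, arbitrarily $C^\infty$-close
to~$\alpha$, with exactly $k$ periodic Reeb orbits. For $k>k_0$ these
forms are degenerate.
\end{thm}

\begin{cor}
\label{cor:main}
(a) Let $n\geq 3$ and $k\geq n+1$, with $k\neq n+2$ if $n\leq 12$. There are
smooth, strictly convex hypersurfaces in $\R^{2n+2}$ with exactly $k$
closed characteristics, and Hamiltonian diffeomorphisms of $\CP^n$ with
exactly $k$ periodic points.

(b) Let $m\geq 5$ and $k\geq k_0:=2\lfloor(m+1)/2\rfloor$, with
$k\neq k_0+1$ if $m\leq 24$. There are Finsler metrics on $S^m$ with
exactly $k$ closed geodesics.

(c) For $n\geq 2$, every $k\geq n+1$ is the number of periodic Reeb orbits
on some closed, connected contact manifold of dimension $2n+1$, with the
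possible exception of $k=n+2$ for $n\in\{3,5,7,9,11\}$.
\end{cor}

\subsection{Boothby--Wang bundles}
Let $\pi\colon(M,\alpha)\rightarrow(B,\omega)$ be a Boothby--Wang
bundle~\cite{bowa58}. Thus $\alpha$ is a connection form on a principal
circle bundle with $\rmd\alpha=\pi^*\omega$, and its Reeb vector field $R$
generates the circle action. For a function $H$ on $B$, let
$\tilde{X}_H$ be the sum of $(H\circ\pi)R$ and the horizontal lift of the
Hamiltonian vector field~$X_H$. We use two facts
from~\cite[Section~3]{agz18}. If $H>0$, then $\tilde{X}_H$ is the Reeb
vector field of $\alpha/(H\circ\pi)$. If $X_H$ generates a circle action,
then so does~$\tilde{X}_H$, once a suitable constant has been added to~$H$.

The lifts of Poisson commuting functions commute. Hence a Hamiltonian action
of a torus $\cT$ on $B$ gives rise to an action of $S^1\times\cT$ on~$M$.

\subsection{Proof of Theorem~\ref{thm:main}}
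Set $r=k-k_0$. Let $d=12$ if $r=1$, and $d=2$ otherwise. A generic circle in
the given torus has the same fixed points as the whole torus. Choose a
subtorus of dimension $d+1$ containing such a circle, and identify it with
the torus $\cT$ of Theorem~\ref{thm:local}. Let $H$ be a Hamiltonian for the
dense one-parameter subgroup of $\cT$ generated by~$\partial_t$.
If $r=0$, take any dense one-parameter subgroup and put $K=H$.

Suppose that $r>0$. The action of $\cT$ is effective, so it has a free orbit.
By the local normal form~\cite{gust84}, an invariant neighbourhood $U$ of this
orbit is equivariantly symplectomorphic to a neighbourhood of
$\cT\times\{0\}$ in $T^*\cT\times\C^{n-d-1}$, where $2n=\dim B$. On $U$ we
have $H=\ell+C$ for a constant~$C$. With the functions $K_I$ of
Theorem~\ref{thm:local} we define
\[ K(t,q,\ell,p,v)=C+\lambda K_{|v|^2/\lambda}(t,q,\ell/\lambda,p/\lambda),
\qquad v\in\C^{n-d-1}.\]
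For small $\lambda>0$ this equals $H$ outside a compact subset of~$U$, and we
extend it by $H$ to all of~$B$. The set $U$ is invariant under the flow
of~$K$. On $U$ this flow preserves~$|v|$, and up to the rescaling of
$(\ell,p)$ it projects to the flow of~$K_{|v|^2/\lambda}$. So the only
periodic orbits of $K$ in $U$ are $r$ degenerate critical points.

For all but countably many $\epsilon$, every non-zero power of
$\exp(\epsilon\partial_t)$ generates a dense subgroup of~$\cT$. The periodic
points outside $U$ of the time-$\epsilon$ map of $K$ are then the $k_0$
fixed points of~$\cT$. This proves~(a).

For (b), normalise $H$ such that $\tilde{X}_H$ belongs to the lifted action
of~$\cT$, and consider $\alpha/(1+\epsilon K\circ\pi)$ for small $\epsilon>0$.
Its Reeb vector field $R+\epsilon\tilde{X}_K$ projects to $\epsilon X_K$. So
the periodic orbits over $U$ are the fibres over the $r$ critical points, and
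they are degenerate. Over $B\setminus U$ the Reeb vector field is
$R+\epsilon\tilde{X}_H$. For all but countably many $\epsilon$ it generates a
dense subgroup of $S^1\times\cT$. A periodic orbit is then an orbit
of the whole group $S^1\times\cT$, that is, the fibre over one of the $k_0$
fixed points. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
For (a), take the standard $n$-torus action on $\CP^n$ and the Hopf
fibration. The contact forms obtained are induced by
hypersurfaces $C^\infty$-close to the round sphere, and these are strictly
convex.

The unit cotangent bundle of the round $S^m$ is a Boothby--Wang
bundle over the Grassmannian of oriented $2$-planes in~$\R^{m+1}$. A maximal
torus of $\mathrm{SO}(m+1)$ has dimension $\lfloor(m+1)/2\rfloor$, and it
acts on this Grassmannian with finite kernel and $k_0$ fixed points. A
hypersurface $C^\infty$-close to the unit cotangent bundle is fibrewise
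strictly convex, so it defines a Finsler metric. This proves~(b).

Part (c) follows from (a), from \cite{agz18} for $n=2$, and from Katok's
metrics on~$S^{n+1}$, which have $n+2$ closed geodesics when $n$ is even. \qed

\section{Critical points without further periodic orbits}
\label{section:local}
For $a\in\R^d$ and $T>0$ we consider the $(d+1)$-torus
\[ \cT=\bigl(\R\times\R^d/\Z^d\bigr)\big/(t+T,q)\sim(t,q+a),\]
and on $T^*\cT$ the Liouville form $\ell\,\rmd t+p\,\rmd q$. The Hamiltonian
vector field of the function $\ell$ is~$\partial_t$. We fix $a$ such that
\begin{equation}
\label{eqn:dioph}
\sum_{\bfn\in\Z^d\setminus\{0\}}|\bfn|^{-d-c}\,
\bigl|\rme^{2\pi\rmi\bfn\cdot a}-1\bigr|^{-1}<\infty
\quad\text{for all $c>0$}.
\end{equation}
Almost every $a$ will do: for $x<1$ close to~$1$, the sum of the $x$th powers
of the terms has finite integral over $a\in[0,1]^d$. By~\eqref{eqn:dioph},
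the orbits of $\partial_t$ are dense in~$\cT$.

\begin{thm}
\label{thm:local}
Let $d=2$ and $r\geq 2$, or $d=12$ and $r=1$. For large $T$ there is a smooth
family of functions $K_I\colon T^*\cT\rightarrow\R$, $I\in\R$, equal to $\ell$
outside a compact subset of $T^*\cT\times\R$, with the following properties:
\begin{itemize}
\item[(i)] $K_0$ has exactly $r$ critical points, all of them degenerate, and
$K_I$ has none for $I\neq 0$.
\item[(ii)] No $K_I$ has a non-constant periodic orbit.
\end{itemize}
\end{thm}

Throughout, $\zeta\colon\R\rightarrow[0,1]$ is a smooth even function with
support in $(-2,2)$ and equal to $1$ on $[-1,1]$.

\subsection{Cancelling singularities}
Let $D\geq 4$ be even. For $z=(t,q)\in\R\times\R^d$ we give $t$ the weight
$\tau=D/2$ and the components of $q$ the weight~$1$. Homogeneity will refer to
these weights, and we put $\|z\|=(t^2+|q|^D)^{1/D}$.

Let $Q$ be a homogeneous
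polynomial of degree $D$ without critical points in $\R^{1+d}\setminus\{0\}$,
let $\Pi$ be a homogeneous polynomial of degree~$\mu$, and let
$\psi\in C_c^\infty$ equal $1$ near~$0$. Then
\begin{equation}
\label{eqn:osc}
\int\rme^{\rmi\xi Q}\,\Pi\psi\,\rmd z=
J(Q,\Pi)\,\xi^{-(d+\tau+\mu)/D}+O(\xi^{-\infty})
\quad\text{as $\xi\rightarrow+\infty$},
\end{equation}
with a constant $J(Q,\Pi)\in\C$ independent of~$\psi$. Indeed, by Euler's
identity the operator $D\xi\partial_\xi+d+\tau+\mu$ turns the integral into
one whose amplitude vanishes near~$0$, and such an integral decays rapidly.

\begin{lem}
\label{lem:Q}
Consider either of the cases
\[ \text{\rm (I)}\;\; d=2,\; D=4,\; \mu=0,\; r\geq 2;\qquad
\text{\rm (II)}\;\; d=12,\; D=10,\; \mu=4,\; r=1.\]
There are homogeneous polynomials $Q_1,\ldots,Q_r$ of degree $D$ and $\Pi$ of
degree~$\mu$, and diagonal matrices $V_1,\ldots,V_r$, such that
\begin{itemize}
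\item[(i)] $(\rmd Q_\alpha)_z(V_\alpha z)>0$ for $z\neq 0$;
\item[(ii)] $\sum_\alpha J(Q_\alpha,1)=0$;
\item[(iii)] $J(Q_1,\Pi)\neq 0$, and in case {\rm (I)} this number is purely
imaginary.
\end{itemize}
\end{lem}

\begin{proof}
In case (I), the set $\{t^2+|q|^4\leq v\}$ has volume $\pi^2v/2$ for $v>0$.
Hence $J(c(t^2+|q|^4),1)=\rmi\pi^2/(2c)$ for real $c\neq 0$. Take $\Pi=1$ and
\[ Q_1=\frac{t^2+|q|^4}{r-1},\;\; V_1=\mathrm{id};\qquad
Q_\alpha=-(t^2+|q|^4),\;\; V_\alpha=-\mathrm{id}\;\;
\text{for $\alpha\geq 2$}.\]
Case (II) is treated in Appendix~\ref{appendix:osc}.
\end{proof}

From here on the two cases are treated together. We set
\[ \kappa=(d+\tau+\mu)/D-1,\]
so that $\kappa=0$ in case~(I) and $\kappa=11/10$ in case~(II).

\subsection{The model Hamiltonians}
\label{subsection:model}
For $\delta\in[0,1]$ put
$b_\delta(y)=\mathrm{sign}(y)\,\rme^{-1/|y|}+\delta y$. Then
\begin{equation}
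\label{eqn:b}
b_\delta'(y)\geq\max\{|b_\delta(y)|,\delta\}\quad\text{for $|y|\leq 1$}.
\end{equation}
Near the point $(\alpha,0)\in\cT$, where $\alpha=1,\ldots,r$, we write
$z=(t-\alpha,q)$, and we define $y$ and $Z$ by
\[ \ell=\int_0^y\rme^{x\,\mathrm{tr}V_\alpha}\,\rmd x,\qquad
Z=\rme^{yV_\alpha}z.\]
This change of coordinates need not be symplectic, but it satisfies
$\rmd\ell\,\rmd z=\rmd y\,\rmd Z$. For $|y|\leq 1$ set
\[ A^\alpha_\delta=Q_\alpha(Z)+b_\delta(y).\]
By Lemma~\ref{lem:Q}~(i), the derivative with respect to $y$ at fixed $z$
satisfies
\begin{equation}
\label{eqn:monotone}
\partial_yA^\alpha_\delta\geq c\|z\|^D+b_\delta'(y)
\end{equation}
for some $c>0$. Fix $c_0>0$ so small that for $\|z\|\leq 2c_0$ and
$|h|\leq c_0$ the equation $A^\alpha_\delta=h$ has a solution
$\ell=\ell^\alpha_\delta(z,h)$ with $|y|<1/2$, and such that the $r$ sets
$\{\|z\|\leq 2c_0\}$ are embedded and disjoint. Put
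\[ L'_\delta(t,q,h)=\sum_\alpha\zeta(\|z\|/c_0)\,
\bigl(\ell^\alpha_\delta(z,h)-h\bigr),
\qquad\text{and write}\quad\mean{g}=\int_{\cT}g\,\rmd t\,\rmd q.\]

\begin{lem}
The function $\mean{L'_\delta}$ is smooth in
$(h,\delta)\in[-c_0,c_0]\times[0,1]$.
\end{lem}

\begin{proof}
It is continuous, and by~\eqref{eqn:monotone} it is smooth away from $(0,0)$.
So it suffices to show that its $h$-derivative extends smoothly. Up to an
additive constant, this derivative is the sum of the densities of the
push-forwards of $\zeta(\|z\|/c_0)\,\rmd y\,\rmd Z$ under
the~$A^\alpha_\delta$. Away from $(y,Z)=(0,0)$ the $A^\alpha_\delta$ are
submersions for all~$\delta$. Replacing the cut-off by $\psi(Z)\zeta(4y)$
therefore changes the sum by a smooth function, and we are left with
\[ \int\Bigl(\sum_\alpha(Q_\alpha)_*(\psi\,\rmd Z)\Bigr)
\bigl(h-b_\delta(y)\bigr)\,\zeta(4y)\,\rmd y.\]
By \eqref{eqn:osc} and Lemma~\ref{lem:Q}~(ii), the measure in large parentheses
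has a rapidly decreasing Fourier transform, hence a smooth density.
\end{proof}

For large $T$ we can choose a bump function $\beta(t)\geq 0$ of integral~$1$,
with support in $(r+1,T)$, such that
$\beta\,|\partial_h\mean{L'_\delta}|\leq 1/2$. Set
\[ L_\delta=L'_\delta-\beta\mean{L'_\delta},\qquad\text{so that}\quad
\mean{L_\delta}=0.\]
We define $A_\delta$ to be the function whose level set $\{A_\delta=h\}$,
$|h|\leq c_0$, is the graph $\{\ell=h+L_\delta(t,q,h)\}$. It equals
$A^\alpha_\delta$ where $\|z\|\leq c_0$, and elsewhere $L_\delta$ is smooth
with $1+\partial_hL_\delta>0$. So for small $\delta\geq 0$ we obtain a smooth
family of smooth functions on $\{|A_0|\leq c_0/2\}$, all independent of~$p$.

The critical set of $A_0$ consists of the $r$ affine spaces
$\{z=0,\,\ell=0\}$. Off this set the flow of $A_0$ satisfies $\dot{t}>0$ and
$\dot{q}=0$. Hence $A_0$ has no non-constant periodic orbits.

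For a smooth function $g$ on $\cT$, let $v=\cS g$ be the solution of
\[ \partial_tv=g-\beta\mean{g},\qquad\int v(0,q)\,\rmd q=0.\]
It is found by solving
\begin{equation}
\label{eqn:cohom}
v(0,q+a)-v(0,q)=\int_0^Tg(t,q)\,\rmd t-\mean{g}
\end{equation}
in Fourier series, and it is smooth by~\eqref{eqn:dioph}. For $\delta>0$, the
generating function $u=\cS L_\delta$ defines a symplectomorphism
\begin{equation}
\label{eqn:action-angle}
(t,q,h+\partial_tu,p)\longmapsto(t+\partial_hu,q,h,p-\partial_qu)
\end{equation}
that transforms $A_\delta$ into~$\ell$. In particular,
$P_\delta:=p-(\partial_q\cS L_\delta)(t,q,A_\delta)$ is a first integral
of~$A_\delta$.

\subsection{Asymptotic notation}
Fix $\eta\in(0,1/100]$. Until the end of Section~\ref{subsection:step}, all
objects are families indexed by a large integer $j$ and a number
$s\in[\eta,1/100]$, and all estimates are uniform in~$s$. We fix an integer
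$m\geq 104/\eta$ and set
\begin{gather*}
\delta=2^{-j}=\eps^D,\qquad w_0=\eps^s,\qquad h_0=w_0^D,\qquad\nu=\eta/4,\\
\gamma=(w_0/\eps)^{1/m},\qquad w_i=\gamma^{-i}w_0,\qquad
\sigma=\gamma^{13}w_0,\qquad
\Lambda=\eps^{D-\mu},\qquad\Lambda_i=\Lambda w_i^{\kappa D}.
\end{gather*}
The scales $w_0>\ldots>w_m=\eps$ form a geometric progression. In both cases
we have $\kappa D\leq d\leq 12$ and
\begin{equation}
\label{eqn:constants}
\gamma^{13}\leq\eps^{-\nu/2},\qquad\sigma\leq\eps^{2\nu},\qquad
\Lambda_i\leq w_i^{d+\tau}\leq w_i^{d+2},\qquad\delta\leq\Lambda_0.
\end{equation}

We consider families $F$ of smooth functions of $(t,q)\in\cT$, $P\in\R^d$,
$I\in\R$ and~$h$, or of some of these variables. Unless stated otherwise,
$|h|\leq h_0$. The functions may also depend smoothly on finitely many
auxiliary parameters in $[0,1]$. Let $\lambda$ and $\Xi$ be positive numbers
or functions that lie between two fixed powers of~$\eps$, with
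$\eps\leq\lambda\leq 1$. We write $F=O_\lambda(\Xi)$ if, for every $c>0$ and
every derivative, one has
\[ \bigl|\partial_t^{k_1}\partial_q^{k_2}\partial_h^{k_3}\partial^{k_4}F\bigr|
\leq\eps^{-c}\,\Xi\,\lambda^{-\tau k_1-|k_2|}\,(\lambda^D+|h|)^{-k_3}\]
for all sufficiently large~$j$. Here $\partial^{k_4}$ acts on $P$, $I$ and the
auxiliary parameters. For constant $\lambda$ and $\Xi$ we write
$F=O^1_\lambda(\Xi)$ if these bounds hold for the integrals over $\cT$ of the
left-hand sides. Powers of $j$ are absorbed by this notation, and an estimate
stays true when $\lambda$ is decreased.

We call $F$ \emph{negligible}, and write $F\equiv 0$, if $F=O_\eps(\eps^x)$
for all~$x$. We say that $F$ is negligible \emph{on}~$\Omega$ if these bounds
hold at all points with $(P,I,h)\in\Omega$. This way of computing modulo
negligible families is familiar from Colombeau algebras.

\begin{lem}
\label{lem:calculus}
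Let $\lambda$ be constant.

(a) If $g=O^1_\lambda(\Xi)$, then $\mean{g}=O_\lambda(\Xi)$ and
$\cS g=O_\lambda(\lambda^{-d}\Xi)$.

(b) Let $\Psi(t,q,P)=(t,q+X,P+Y)$ with $X=O_\lambda(\Xi_0)$,
$\Xi_0\leq\sigma\lambda$, and $Y=O_\lambda(\sigma)$. Then $\Psi$ is a
diffeomorphism whose inverse satisfies the same estimates. Composition with
$\Psi$ preserves each class $O_\lambda(\Xi)$, and within it the property of
being negligible on~$\Omega$. If $\partial_qg=O^1_\lambda(\Xi_1)$ and
$\partial_Pg=O^1_\lambda(\Xi_2)$, then
\[ g\circ\Psi-g=O^1_\lambda(\Xi_1\Xi_0+\Xi_2\sigma).\]
This difference is negligible on $\Omega$ if $X$ and $\partial_Pg$ are.
\end{lem}

\begin{proof}
(a) The Fourier coefficients of the right-hand side of~\eqref{eqn:cohom} are
bounded by $\eps^{-c}\Xi(1+\lambda|\bfn|)^{-d-c}$. So \eqref{eqn:dioph} gives
the required bound on $v(0,\cdot)$. The rescaled Sobolev inequality in $q$
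gives the same bound on $\int_0^T\sup_q|g|\,\rmd t$, and hence we have it
for~$v$. All derivatives other than $\partial_t$ commute with~$\cS$. For the
$t$-derivatives use the equation for~$v$, together with
$g=O_\lambda(\lambda^{-d-\tau}\Xi)$, which is the Sobolev inequality
in~$(t,q)$.

(b) In the variables $(t/\lambda^\tau,q/\lambda,P)$, every derivative of
$\Psi-\mathrm{id}$ is at most $\eps^{-c}\sigma$. The statements about the
inverse and about $O_\lambda(\Xi)$ follow by the chain rule. For the others,
expand $g\circ\Psi$ by Taylor's formula in $(X,Y)$. The remainder of order $l$
is $O_\lambda(\eps^{-C}\sigma^l)$ with $C$ independent of~$l$, so it may be
ignored for large~$l$. Each term of positive order contains either a factor
$X$ and a derivative of~$\partial_qg$, or a factor $Y$ and a derivative
of~$\partial_Pg$. Every further factor of $X$ or~$Y$, together with the
corresponding derivative, contributes $O_\lambda(\sigma)$.
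\end{proof}

The next lemma will spare us all Lipschitz estimates. Its proof imitates the
use of the Schwarz lemma in the Earle--Hamilton theorem~\cite{eaha70}.
Call an operation on families \emph{natural} if it is well defined modulo
negligible families, applies with any number of auxiliary parameters, and
commutes (modulo negligible families) with giving a parameter a value, which
may depend on $j$ and~$s$.

\begin{lem}
\label{lem:fixed}
Let $\cB$ be one of the classes $O_\lambda(\Xi)$ or $O^1_\lambda(\Xi)$, with
$\lambda,\Xi$ constant, possibly restricted to functions supported in a given
set. Let $\cF\colon\cB\rightarrow\eps^{x_0}\cB$ be natural, where $x_0>0$.
Then $\cF(F)\equiv F$ has a solution in~$\cB$, unique modulo negligible
families. It depends naturally on any data on which $\cF$ depends naturally.
If $\cF$ preserves the property of being negligible on~$\Omega$, then the
solution is negligible on~$\Omega$.
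\end{lem}

\begin{proof}
Suppose that $F,F'\in\cB$ and $F'-F\in\eps^x\cB$ with $x\geq 0$. With a new
parameter $\theta\in[0,1]$, the family $F_\theta=F+\theta\eps^{-x}(F'-F)$ lies
in~$\cB$. Thus
\[ \cF(F')-\cF(F)\equiv\int_0^{\eps^x}\partial_\theta\cF(F_\theta)\,
\rmd\theta\in\eps^{x+x_0}\cB.\]
This implies uniqueness, and uniqueness implies natural dependence. It also
shows that $\Delta_l=\cF^{l+1}(0)-\cF^l(0)$ lies in $\eps^{lx_0}\cB$. Choose
$j_l\nearrow\infty$ such that for $j\geq j_l$ the corresponding estimates for
$\Delta_l$ hold with $c=1$ for all derivatives of order at most~$l$. Define
$F=\sum_{l\colon j_l\leq j}\Delta_l$, a finite sum for each~$j$. Then
$F-\cF^l(0)\in\eps^{lx_0}\cB$ for every~$l$, which gives the remaining claims.
\end{proof}

\subsection{Linearisation with a counterterm}
Call a function $G(t,q,P)$ \emph{trivial} if there is a diffeomorphism $\Phi$
of $\cT\times\R^d$ such that $\Phi^*(P\,\rmd q+G\,\rmd t)-P\,\rmd q$ is exact.
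The kernel of $\rmd(P\,\rmd q+G\,\rmd t)$ is then spanned by
$\Phi_*\partial_t$, so it has no closed leaves. In this definition $I$ and $h$
are parameters. Neighbourhoods of a set $\Omega$ will be measured in the
coordinates $(P,I,h/h_0)$.

\begin{prop}
\label{prop:kam}
Let $G=g_1+\cdots+g_m$, where
\begin{equation}
\label{eqn:gi}
g_i=O^1_{w_i}(w_{i-1}^{d+2}),\qquad\partial_Pg_i=O^1_{w_i}(\Lambda_{i-1}).
\end{equation}
Then there are functions $R_i(P,I,h)=O_{w_i}(\sigma\Lambda_{i-1})$, depending
naturally on $g_1,\ldots,g_m$, and a trivial function
\[ \tilde{G}\equiv G-\beta\Bigl(\mean{G}+\sum_iR_i\Bigr).\]
If all $\partial_Pg_i$ are negligible on~$\Omega$, so are the~$R_i$. If all
$\partial_Pg_i$ vanish on the $j^{-3}$-neighbourhood of~$\Omega$, one can
arrange that $\tilde{G}=G-\beta\mean{G}$ on~$\Omega$.
\end{prop}

\begin{proof}
Put $\Xi_i=\Lambda_{i-1}w_i^{-d}$. These numbers increase with~$i$, since
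$\kappa D\leq d$, and by \eqref{eqn:constants} we have
\begin{equation}
\label{eqn:small}
\Xi_i/w_i\leq w_{i-1}^{d+2}w_i^{-d-1}\leq\sigma.
\end{equation}
Starting from $\Phi_0=\mathrm{id}$, we construct functions $H_i$ and maps
$\Phi_i(t,q,P)=(t,q+X_i,P+Y_i)$ with
\begin{equation}
\label{eqn:XY}
X_i=O_{w_i}(\Xi_i),\qquad Y_i=O_{w_i}(\sigma),
\end{equation}
such that $\Phi_i^*\bigl(P\,\rmd q+(H_1+\cdots+H_i)\,\rmd t\bigr)-P\,\rmd q$ is
exact.

Suppose $\Phi_{i-1}$ has been found. Given $E=O^1_{w_i}(\Lambda_{i-1})$, define
\[ v=\cS(g_i+E),\qquad g=g_i-\beta\mean{g_i+E},\qquad
\Psi(t,q,P)=\Phi_{i-1}(t,q,P+\partial_qv),\]
and $\cF(E)=g\circ\Psi-g$. Lemma~\ref{lem:calculus}~(a) and \eqref{eqn:small}
give
\begin{equation}
\label{eqn:v}
\partial_qv=O_{w_i}(\sigma),\qquad\partial_Pv=O_{w_i}(\Xi_i).
\end{equation}
Hence $\Psi$ satisfies the estimates~\eqref{eqn:XY}. The function $g$
satisfies~\eqref{eqn:gi}, so Lemma~\ref{lem:calculus}~(b) yields
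\[ \cF(E)=O^1_{w_i}\bigl(w_{i-1}^{d+2}w_i^{-1}\,\Xi_i+
\Lambda_{i-1}\sigma\bigr)=O^1_{w_i}(\sigma\Lambda_{i-1}).\]
By Lemma~\ref{lem:fixed} there is a solution $E=E_i$ of $\cF(E)\equiv E$. For
this choice of $E$ we put
\[ R_i=\mean{E_i},\qquad H_i=(\partial_tv)\circ\Psi^{-1}.\]
Since $\partial_tv=g+E_i\equiv g\circ\Psi$, we have
$H_i\equiv g_i-\beta(\mean{g_i}+R_i)$. Define $\Phi_i$ by
\[ \Phi_i(t,q+\partial_Pv,P)=\Psi(t,q,P).\]
Then \eqref{eqn:XY} follows from \eqref{eqn:v} and
Lemma~\ref{lem:calculus}~(b). Modulo exact forms,
\[ \Psi^*\bigl(P\,\rmd q+(H_1+\cdots+H_i)\,\rmd t\bigr)=
(P+\partial_qv)\,\rmd q+\partial_tv\,\rmd t=P\,\rmd(q+\partial_Pv).\]
This completes the inductive step, and we set $\tilde{G}=H_1+\cdots+H_m$.

If $\partial_Pg_i$ and $X_{i-1}$ are negligible on~$\Omega$, then $\cF$
preserves this property by Lemma~\ref{lem:calculus}~(b). So $E_i$ has it, and
therefore $\partial_Pv$ and $X_i$ have it too. By induction, all $E_i$ and
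$R_i$ are negligible on~$\Omega$.

For the last claim, apply this to the $j^{-3}$-neighbourhood of~$\Omega$.
After a negligible change, made at each step by a cut-off whose derivatives
are bounded by powers of~$j$, we may assume that $E_i$ vanishes on the
$j^{-3}/2$-neighbourhood. There $v=\cS g_i$ and $\partial_Pv=0$. All our maps
move $P$ by far less than~$j^{-3}$. So near $\Omega$ none of them moves~$q$,
and $H_i=g_i-\beta\mean{g_i}$ on~$\Omega$.
\end{proof}

\subsection{Halving the parameter}
\label{subsection:step}
We regard $A_\delta$ as a function on a subset of $T^*\cT\times\R$ that does
not depend on the last coordinate~$I$. The set
\[ U_j(h_0)=\bigl\{|(P_{2^{-j}},I)|<1/j,\;\;|A_{2^{-j}}|<h_0/j\bigr\}\]
is open, relatively compact, and invariant under the flow of~$A_{2^{-j}}$.

\begin{prop}
\label{prop:step}
For $j\geq j(\eta)$ and $s\in[\eta,1/100]$ there is a smooth function $K'$ on
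$U_j(h_0)$ with the following properties:
\begin{itemize}
\item[(i)] $K'=A_\delta$ outside a compact subset of $U_j(h_0)$.
\item[(ii)] The closure of $U_{j+1}(h_0)$ lies in $U_j(h_0)$, and there
$K'=A_{\delta/2}$.
\item[(iii)] For each $I$, the function $K'$ has neither critical points nor
periodic orbits.
\item[(iv)] $\|K'-A_\delta\|_{C^l}\leq\eps$ for $l\leq 1/(10s)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The ansatz.}
Let $\rho=1/(j+\frac12)$. Choose a cut-off $\chi\colon\R\rightarrow[0,1]$ with
$\chi(x)=1$ for $|x|\leq\rho-j^{-3}$ and $\chi(x)=0$ for $|x|\geq\rho+j^{-3}$,
whose derivatives are bounded by powers of~$j$. Put
\[ e(P,I,h)=\delta-\frac{\delta}{2}\,\chi(|(P,I)|)\,\chi(h/h_0).\]
Let $\cB$ be the class of functions $f(h,P,I)=O_\eps(\eps^\nu\Lambda)$, defined
for all $h\in\R$, that vanish for $|h|\geq 2h_0$. For $f\in\cB$ set
\[ \cH=A_e+\chi(h/h_0)\,\varphi\,\Pi(Z)\,\zeta(\|Z\|/w_0),\qquad
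\varphi=\partial_y\bigl[f(b_e(y),P,I)\bigr].\]
The second summand is present near the first point $(1,0)\in\cT$ only. Thus
$\cH$ is a function of $(t,q,\ell,P,I,h)$.

By distinguishing $|y|\geq 1/j$ from $|y|\leq 1/j$, one sees that each
derivative of $b_e(y)$ with respect to $(y,P,I,h/h_0)$ is bounded by a power
of $j$ times $|b_e(y)|+\delta$. This factor cancels the cost of a derivative
of $f$ in its first argument. Hence
\begin{equation}
\label{eqn:phi}
\text{all derivatives of $\varphi$ in $(y,P,I,h/h_0)$ are at most
$\eps^{\nu-c}\Lambda$},
\end{equation}
for any $c>0$ and large~$j$. This is where the flatness of $b_0$ is used.

\emph{Step 2: The level sets.}
Put $w=(\|z\|^{2D}+h^2+\delta^2)^{1/(2D)}$ on the $r$ sets $\{\|z\|\leq c_0\}$,
and $w=1$ elsewhere. Let $\ow=\min\{w,w_0\}$. Notice that
$\delta\leq\Lambda w^\mu\leq w^D$. So the second summand of $\cH$ and its
$y$-derivatives are bounded by $\eps^{\nu-c}w^D$. At a solution of $\cH=h$
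with $\|z\|\leq c_0$, it follows that $\|z\|^D+|b_e(y)|+\delta$ is comparable
to~$w^D$. By \eqref{eqn:b} and \eqref{eqn:monotone}, at such a solution
$\partial_y\cH$ is at least a positive constant times~$w^D$. The equation
$\cH=h$ therefore has a unique solution
\[ \ell=h+L(t,q,P,I,h).\]
At this solution, $\cH-h$ and its $y$-derivatives satisfy the bounds
$O_{\ow}(w^D)$, and $\partial_P\cH$ and its $y$-derivatives satisfy the bounds
$O_{\ow}(\Lambda w^\mu)$. Implicit differentiation gives
\begin{equation}
\label{eqn:L}
L=O_{\ow}(1),\qquad\partial_PL=O_{\ow}(\Lambda w^{\mu-D}).
\end{equation}
Outside the sets $\{\|z\|\leq c_0\}$ these estimates are clear.
The same argument shows that $L_{\delta'}=O_w(1)$ for
$\delta'\in[\delta/2,\delta]$, and that each derivative with respect to
$\delta'$ costs a factor~$w^{-D}$.

Set
\[ \Lout=\bigl(1-\zeta(w/w_0)\bigr)L_\delta,\qquad G=L-\Lout.\]
There is a constant $C_0$ such that for $w\geq C_0w_0$ we have
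$G=L_e-L_\delta=O_{w_0}(\delta w^{-D})$. We split $G$ into the pieces
$g_i=(\zeta_{i-1}-\zeta_i)G$, where $\zeta_0=1$, $\zeta_m=0$, and
$\zeta_i=\zeta(w/w_i)$ for $0<i<m$. On the support of $g_i$ we have
$\ow\geq w_i$, and for $i\geq 2$ also $w\leq 2w_{i-1}$. For small $x$, the
following bounds hold for integrals over~$\cT$:
\[ \int_{w\leq x}1\leq Cx^{d+\tau},\qquad
\int_{w\leq x}w^{\mu-D}\leq Cjx^{\kappa D},\qquad\int w^{-D}\leq Cj.\]
The last one uses $d+\tau\geq D$. Together with \eqref{eqn:constants} and
\eqref{eqn:L}, they show that the $g_i$ satisfy~\eqref{eqn:gi}. We apply
Proposition~\ref{prop:kam} and define the counterterm
\[ N(P,I,h)=\mean{L}+\sum_iR_i.\]

\emph{Step 3: The counterterm.}
Replace $f$ by $\theta f$, $\theta\in[0,1]$, for a moment. For $\theta=0$ we
have $L=L_e$, and so $\mean{L}=0$. The derivative $\partial_\theta L$ at
$\theta=0$ is minus the second summand of~$\cH$, divided by
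$\partial_\ell A_e$. Its integral over $\cT$ is thus $-\chi(h/h_0)$ times the
density at $h$ of the push-forward of
\[ \varphi\,\Pi(Z)\,\zeta(\|Z\|/w_0)\,\rmd y\,\rmd Z\]
under $Q_1(Z)+b_e(y)$, with $e$ held fixed. This density is the convolution
$\cK*\partial_hf$ in the variable~$h$, where
\[ \cK=(Q_1)_*\bigl(\Pi(Z)\,\zeta(\|Z\|/w_0)\,\rmd Z\bigr).\]
In the implicit differentiation of Step~2, each $\theta$-derivative yields a
factor $\eps^\nu\Lambda w^{\mu-D}\leq\eps^\nu$, and $\partial_\theta L$
vanishes for $w\geq C_0w_0$. Hence
$\partial_\theta^2g_i=O^1_{w_i}(\eps^{2\nu}\Lambda_{i-1})$. Taylor's formula
now gives
\begin{equation}
\label{eqn:N}
N=-\chi(h/h_0)\,\cK*\partial_hf+\sum_iN_i,
\end{equation}
where
\[ N_i=R_i+\int_0^1(1-\theta)\mean{\partial_\theta^2g_i}\,\rmd\theta
=O_{w_i}(\eps^{2\nu}\Lambda_{i-1}).\]

\emph{Step 4: The choice of $f$.}
We want $N$ to vary with $h$ on the coarse scale $h_0$ only. Write
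$\hat{F}(\xi)=\int\rme^{\rmi\xi h}F\,\rmd h$, and let $\cD$ be the real
Fourier multiplier with symbol $\rmi\xi^\kappa/J(Q_1,\Pi)$ for $\xi>0$.
By \eqref{eqn:osc} and scaling, for $F\in C_c^\infty(\R)$ we have
\begin{equation}
\label{eqn:parametrix}
\cK*\partial_h\cD F=F+S_{h_0}*F,\qquad S_{h_0}=h_0^{-1}S(\,\cdot\,/h_0).
\end{equation}
Here $S$ is a fixed function whose Fourier transform is bounded and rapidly
decreasing, so all its derivatives are bounded. In case~(I), $\cD$ is
multiplication by a constant. In case~(II) we have $0<\kappa<2$, and a dyadic
decomposition of the symbol gives
\[ \|\cD F\|_\infty\leq C\bigl(x^{-\kappa}\|F\|_\infty+
x^{2-\kappa}\|F''\|_\infty\bigr)\quad\text{for all $x>0$}.\]
Moreover, $\cD$ commutes with $\partial_h$, and
$[h\partial_h,\cD]=-\kappa\cD$. The bounds in $h$ that define $O_\lambda$
amount to bounds on iterated derivatives along $\lambda^D\partial_h$ and
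$h\partial_h$. So in both cases $\cD$ takes compactly supported functions of
class $O_\lambda(\Xi)$ to functions of class
$O_\lambda(\lambda^{-\kappa D}\Xi)$ on~$\R$.

Define
\[ N_*=\zeta(2h/h_0)\sum_iN_i,\qquad\cF(f)=\zeta(h/h_0)\,\cD N_*.\]
Estimating each summand on its own scale, we find
\[ \cD N_*=O_\eps(\eps^{2\nu}\gamma^{\kappa D}\Lambda)
=O_\eps(\eps^{3\nu/2}\Lambda).\]
Thus $\cF\colon\cB\rightarrow\eps^{\nu/2}\cB$ is a natural operation, and
Lemma~\ref{lem:fixed} provides a solution of $\cF(f)\equiv f$. We fix
this~$f$. By \eqref{eqn:N} and \eqref{eqn:parametrix}, with
$\chi=\chi(h/h_0)$,
\[ N\equiv(1-\chi)\sum_iN_i-\chi\,S_{h_0}*N_*+
\chi\,\cK*\partial_h\bigl[(1-\zeta(h/h_0))\,\cD N_*\bigr].\]
The first term and the function in square brackets are $O_\eps(\Lambda)$ and
vanish for $|h|\leq h_0/(2j)$, so they are $O_{w_0}(\Lambda)$. The measure
$\cK$ has total variation at most $Ch_0$. In the second term we let the
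$h$-derivatives fall on~$S_{h_0}$. It follows that
\begin{equation}
\label{eqn:coarse}
N=O_{w_0}(\Lambda).
\end{equation}

Suppose that an element of $\cB$ is negligible on the set
$\{||(P,I)|-\rho|\geq j^{-3}\}$, where $\partial_Pe=0$. Then so are the
corresponding $\partial_PL$ and $\partial_\theta L$, and hence the~$N_i$.
Since $\cD$ acts on $h$ alone, $\cF$ preserves this property. By
Lemma~\ref{lem:fixed}, our $f$ is negligible on that set. After a negligible
change we may assume that $f=0$ for $||(P,I)|-\rho|\geq 2j^{-3}$.

\emph{Step 5: The new Hamiltonian.}
Write $|\cdot|_*=\max\{|(P,I)|,|h|/h_0\}$. We have $L=L_\delta$ for
$|\cdot|_*\geq\rho+2j^{-3}$, and $L=L_{\delta/2}$ for
$|\cdot|_*\leq\rho-2j^{-3}$. Take $\tilde{G}$ from Proposition~\ref{prop:kam}
with $\Omega=\{||\cdot|_*-\rho|\geq 3j^{-3}\}$, and put
\[ u_0=\cS\Lout=O_{w_0}(w_0^{-d}),\qquad\tilde{L}=\tilde{G}+\partial_tu_0.\]
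Since $G-\beta\mean{G}+\partial_tu_0=L-\beta\mean{L}$, we obtain
$\tilde{L}\equiv L-\beta N$ and
\begin{equation}
\label{eqn:match}
\tilde{L}=L_\delta\;\;\text{for $|\cdot|_*\geq\rho+3j^{-3}$},\qquad
\tilde{L}=L_{\delta/2}\;\;\text{for $|\cdot|_*\leq\rho-3j^{-3}$}.
\end{equation}
We now relate $P$ to the momentum $p$ by
\[ P=p-\partial_qu_0(t,q,h),\]
and we let $\Sigma_{h,I}\subset T^*\cT$ be the hypersurface
$\{\ell=h+\tilde{L}\}$. The Liouville form restricts to it as
\[ P\,\rmd q+\tilde{G}\,\rmd t+h\,\rmd t+\rmd u_0.\]
As $\tilde{G}$ is trivial, $\Sigma_{h,I}$ has no closed characteristics.

The hypersurface $\Sigma_{h,I}$ is also given by
\[ h=\cH(t,q,\ell+L-\tilde{L},P,I,h)=:A_\delta(t,q,\ell)+F(t,q,\ell,p,I,h).\]
We have $L-\tilde{L}=O_{w_0}(\Lambda)$ by~\eqref{eqn:coarse}, and
$e-\delta=O_{w_0}(\delta)$. Moreover, a derivative of $P$ of order $l\geq 1$
is at most $\eps^{-c}w_0^{-13-10l}$. With \eqref{eqn:phi} and the smoothness
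of $A_\delta$ up to $\delta=0$, the chain rule gives
\[ \|F\|_{C^l}\leq\eps^{-c}\Lambda w_0^{-23l}\leq\eps^{3/2}\quad
\text{for $l\leq 1/(10s)$},\]
because $\Lambda\leq\eps^4$. Only orders $l\leq 1/(10\eta)$ occur here, so the
estimate holds for all $j$ beyond some bound depending on~$\eta$. The function
$F$ vanishes for $|h|\geq h_0/j$, and we extend it by zero to all $h\in\R$.
The equation $h=A_\delta+F$ then has a unique solution $h=K'(t,q,\ell,p,I)$,
which is smooth and satisfies~(iv). On $U_j(h_0)$ we have $|K'|\leq h_0$. For
$|h|\leq h_0$ the level sets of $K'$ are the $\Sigma_{h,I}$, and along them
$\partial_\ell K'>0$. This proves~(iii).

Finally, let $\delta'\in\{\delta,\delta/2\}$. Step~2 applies with the constant
$\delta'$ in place of $e$ and with $f=0$. So $L_{\delta'}-\Lout$ is a sum of
terms satisfying~\eqref{eqn:gi}, and as in \eqref{eqn:v} we find that on
$\{A_{\delta'}=h\}$,
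\[ P-P_{\delta'}=\partial_q\cS(L_{\delta'}-\Lout)=O_\eps(\sigma).\]
Also $|A_\delta-A_{\delta/2}|\leq C\delta$, and changing $h$ by this amount
changes $P$ and $h/h_0$ by less than~$\eps$. All these errors are
exponentially small in~$j$, whereas $\rho$ has distance of order $j^{-2}$ from
$1/j$ and $1/(j+1)$. So (i) and (ii) follow from~\eqref{eqn:match}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
Choose $j_0$ and a sequence $\eta_j\in(0,1/100]$, $j\geq j_0$, that tends to
zero so slowly that $j\geq j(\eta_j)$. Put
$s_j=\max_{j_0\leq i\leq j}i\eta_i/j$. Then $s_j\in[\eta_j,1/100]$,
$s_j\rightarrow 0$, and $2^{-js_j}$ is non-increasing. By
Proposition~\ref{prop:step}~(ii), each of the sets $U_j=U_j(2^{-js_j})$
contains the closure of the next.

We define functions $K^j$ on $U_{j_0}$ with $K^j=A_{2^{-j}}$ on~$U_j$. Start
with $K^{j_0}=A_{2^{-j_0}}$, and obtain $K^{j+1}$ by replacing $K^j$ on $U_j$
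with the function $K'$ of Proposition~\ref{prop:step} for $s=s_j$. The set
$U_j$ is invariant under the flows of both $K^j$ and~$K^{j+1}$. By induction,
no $K^j$ has critical points or periodic orbits. For each $l$ we have
$\|K^{j+1}-K^j\|_{C^l}\leq 2^{-j/D}$ once $j$ is large. So the $K^j$ converge
in $C^\infty$ to a function~$K$.

This function agrees with $K^j$ outside a compact subset of~$U_j$. Hence every
$U_j$ is invariant under the flow of~$K$, and all critical points and periodic
orbits of $K$ lie in $U_\infty=\bigcap_jU_j$. On $U_\infty$ we have $I=0$, and
every derivative of $K$ there is the limit of the corresponding derivatives of
the~$A_{2^{-j}}$, that is, it equals that of~$A_0$. The orbits of $K$ in
$U_\infty$ are therefore orbits of~$A_0$. By Section~\ref{subsection:model},
the only periodic ones are the points of $U_\infty$ in the $r$ spaces
$\{z=0,\,\ell=0\}$.

On each of these spaces, $A_\delta$ vanishes and $P_\delta-p$ is constant. Its
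intersections with the closures of the $U_j$ are thus nested closed balls of
radius $1/j$ in the coordinates $(p,I)$, and they have exactly one point in
common. So $K$ has exactly $r$ critical points. They are degenerate, since
$A_0$ does not depend on~$p$.

It remains to transport $K$ by the symplectomorphism \eqref{eqn:action-angle}
for $\delta=2^{-j_0}$, and to extend the result by~$\ell$. \qed

\begin{rem}
The argument needs $\tau>1$, so that the displacements in $P$ are small, and
$d+\tau\geq D$, so that the mean time spent near the critical points stays
bounded. With $\tau=D/2$ these conditions force $d\geq 2$. This is why the
construction starts in dimension seven.
\end{rem}

\appendix

\section{A vanishing oscillatory integral}
\label{appendix:osc}
For $1<\lambda<2$ and a measure $F$ on $\R$ with a smooth density near~$0$, we
use the finite part
\[ \mathrm{fp}_\lambda(F)=\int_\R|u|^{-\lambda}\bigl(F(u)-F(0)\bigr)\,\rmd u.\]
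It is the analytic continuation of $\int|u|^{-\lambda}F$ from $\lambda<1$, so
it may be computed after a smooth change of variable.

\begin{proof}[Proof of Lemma~\ref{lem:Q} in case {\rm (II)}]
Write $q=(x,x')\in\R^6\times\R^6$, and let $c$ be the cosine of the angle
between $x$ and~$x'$. For $R>1$ and an odd polynomial $g$ of degree at
most~$5$, the function
\[ Q=t^2+|x|^{10}-|x'|^{10}+R\,|x|^5|x'|^5g(c)\]
is a homogeneous polynomial of degree~$10$. With $V(t,x,x')=(t,x,-x')$ we have
\[ \rmd Q_z(Vz)=2t^2+10|x|^{10}+10|x'|^{10},\]
so (i) holds. Let $\Pi_0=1$ and $\Pi_1=(x\cdot x')^2$. We shall choose $R$ and
$g$ such that $J(Q,\Pi_0)=0$ and $J(Q,\Pi_1)\neq 0$.

In terms of $u=|x|^{10}-|x'|^{10}$, $\varrho=|x|^5|x'|^5$ and~$c$, the measure
$\Pi_i\,\rmd q$ is a constant multiple of
\[ \varrho^{\lambda_i-1}(u^2+4\varrho^2)^{-1/2}\,c^{2i}(1-c^2)^{3/2}\,
\rmd u\,\rmd\varrho\,\rmd c,\qquad\lambda_0=6/5,\;\;\lambda_1=8/5.\]
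Let $F_i$ be the push-forward of $c^{2i}(1-c^2)^{3/2}\,\rmd c$ under~$g$, and
put $m_R(u)=(u^2+4/R^2)^{-1/2}$. Both are even. In \eqref{eqn:osc} we use the
cut-off $\zeta(t)\zeta(u)\zeta(\varrho)$, rescale $u$ and $\varrho$ by~$\xi$,
and let $\xi\rightarrow\infty$. The $t$-integral contributes a Fresnel factor.
The $u$-integral tends to $\hat{m}_R(R\varrho)$. Integration by parts bounds
it, uniformly in~$\xi$, by $C(1+|\log\varrho|)$ for $\varrho\leq 1$ and by
$C\varrho^{-2}$ for $1\leq\varrho\leq 2\xi$. By dominated convergence and
Plancherel's formula,
\[ J(Q,\Pi_i)=C\int_0^\infty\varrho^{\lambda_i-1}\,\hat{m}_R(R\varrho)\,
\hat{F}_i(R\varrho)\,\rmd\varrho
=C_iR^{-\lambda_i}\,\mathrm{fp}_{\lambda_i}(m_R*F_i).\]
The constants $C_i\neq 0$ do not depend on $R$ or~$g$, and the finite part is
a real number.

Let $g$ range over a compact set of odd polynomials with $g(c)/c>0$ on
$[-1,1]$. Then $F_i$ has a smooth density near~$0$. As $R\rightarrow\infty$,
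the function $m_R/(2\log R)$ tends to the Dirac measure at~$0$, and outside any
neighbourhood of $0$ it tends to zero uniformly, with all derivatives. So
$m_R*F_i/(2\log R)$ converges to $F_i$ weakly, and in $C^2$ near~$0$.
Therefore, uniformly in~$g$,
\[ \frac{\mathrm{fp}_{\lambda_i}(m_R*F_i)}{2\log R}\longrightarrow
\mathrm{fp}_{\lambda_i}(F_i).\]

For $i=1$ the limit is the convergent integral
\[ \int_{-1}^1|g(c)|^{-8/5}\,c^2(1-c^2)^{3/2}\,\rmd c>0.\]
For $i=0$ it is
\[ \int_\R|c|^{-6/5}\bigl(W(c)-W(0)\bigr)\,\rmd c,\qquad
W(c)=\bigl(g(c)/c\bigr)^{-6/5}(1-c^2)^{3/2},\]
where $W$ is extended by zero outside $[-1,1]$. This is negative for
$g_-(c)=c$. For $g_+(c)=c\,((c^2-\frac12)^2+\epsilon)$ it tends to $+\infty$ as
$\epsilon\searrow 0$, and we fix $\epsilon>0$ such that it is positive.

Now let $g$ run through the segment from $g_-$ to~$g_+$, and take $R$ large.
Then $J(Q,\Pi_1)\neq 0$ on the whole segment, while the continuous real
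function $J(Q,\Pi_0)/C_0$ changes sign. At one of its zeros, $Q_1=Q$, $V_1=V$
and $\Pi=\Pi_1$ have the required properties.
\end{proof}

\end{document}
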